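# Vacuum black holes on multi-centred gravitational instantons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that five-dimensional vacuum gravity has regular, non-degenerate black holes on multi-Taub-NUT instantons, and on asymptotically locally Euclidean (ALE) Gibbons–Hawking instantons, with any number of centres. This includes the double-centred Taub-NUT case left open by Chen and Teo. With four or more centres, the solutions have only one rotational Killing field. The same construction gives regular vacuum black lenses with Kaluza–Klein or Taub-NUT asymptotics. We also show that no static black hole or black ring sits on the Eguchi–Hanson instanton, or on any other non-flat hyper-Kähler ALE instanton.

## 1. Introduction

In five dimensions, the product of a time line and a gravitational instanton solves the vacuum Einstein equations, and one can ask whether this background can carry a black hole. Chen and Teo [1] gave examples on the instantons then known with $U(1)\times U(1)$ isometry and at most two fixed points, or nuts. The one case they could not treat was double-centred Taub-NUT. On Eguchi–Hanson they found a rotating black hole, whose global regularity was later proved in [2], but they left open whether a static one exists.

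Later work has supplied black rings on single-centred Taub-NUT [3]. Harmonic-map methods give biaxisymmetric solutions with general rod structures, but exclude conical singularities only in special cases [4]. The static multi-centred solutions of [5] do have such singularities. Balanced vacuum solutions with arbitrarily many centres are known when the horizons are degenerate [6], and these need not be biaxisymmetric.

For a non-degenerate rotating horizon, the rigidity theorem guarantees one rotational symmetry [7], and Reall conjectured that black holes with only one exist [8]. There is perturbative evidence for this [9], but we know of no existence proof in five-dimensional vacuum gravity with a non-degenerate horizon. Regular black lenses are known in supergravity [10], while the simplest asymptotically flat vacuum black lens has been ruled out [11].

Our backgrounds are the Gibbons–Hawking instantons [12]
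$$
V^{-1}(d\psi+A)^2+V\,dx\cdot dx,\qquad V=V_\infty+\frac1{|x|}+\sum_{j=1}^N\frac1{|x-p_j|},\qquad dA=*dV, \tag{1.1}
$$
where $\psi$ has period $4\pi$. They are multi-Taub-NUT for $V_\infty>0$ and ALE for $V_\infty=0$.

We take the $p_j$ to be distinct unit vectors forming a *symmetric set*. This means that their symmetry group in $O(3)$ is transitive on them, and that the stabiliser of $p_1$ fixes only the multiples of $p_1$. Examples are a single point, an antipodal pair, a regular $N$-gon on a great circle, and the Platonic solids. Thus every $N\ge1$ occurs.

We call a stationary black hole *regular* if its exterior is smooth and has a time function with timelike gradient, and if its metric extends smoothly to a connected bifurcate Killing horizon. This excludes conical, orbifold and Dirac–Misner singularities, and closed timelike curves. We prove three results.

**Theorem A.** *Fix a symmetric set and $V_\infty\ge0$. For every sufficiently large $L$ there is a regular vacuum black hole $g_L$ with an $S^3$ horizon and the following properties.*

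1. *Its exterior is diffeomorphic to $\mathbb R$ times the instanton (1.1) with a ball about the nut $x=0$ removed. It has the same asymptotic type as that background.*
2. *As $L\to\infty$, $g_L/(3\sqrt3L)$ converges to $-dt^2$ plus (1.1), smoothly on compact sets away from the centres.*
3. *If $N\ge3$, the identity component of its isometry group is exactly $\mathbb R\times U(1)$.*

**Theorem B.** *For all integers $N,P\ge1$ there are regular vacuum black holes with lens-space horizon $L(P,1)$ and $N$ nuts outside it. They are asymptotic to a circle bundle over $M^{1,3}$ with finite fibre and Chern number $N-P$. In particular, every $L(P,1)$ occurs with $M^{1,3}\times S^1$ asymptotics, and with the asymptotics of single-centred Taub-NUT.*

**Theorem C.** *There is no static vacuum black hole with non-degenerate horizon components of topology $S^3$ or $S^1\times S^2$ on a non-flat hyper-Kähler ALE instanton. No spatial symmetry is assumed.*

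The precise hypotheses of Theorem C are given in Sec. 7.

We use Maison's reduction [13] in place of the rod structure, since it needs only two Killing fields. Let $h$ be a Riemannian three-metric. Let $\chi$ be a field of quadratic forms on $\mathbb R^3$ with signature $(+,+,-)$ and determinant $-1$, and put $J=\chi^{-1}d\chi$. Suppose that
$$
d*_hJ=0,\qquad \mathrm{Ric}(h)=\tfrac14\,\mathrm{tr}(J\otimes J). \tag{1.2}
$$
Then, for any constant vector $e$ with $Z=\chi(e,e)>0$, the metric
$$
g=\lambda(\Theta,\Theta)+Zh,\qquad \lambda(X,X)=\frac{\chi(e,X)^2}{Z}-\chi(X,X),\qquad d\Theta=*_hJe \bmod e \tag{1.3}
$$
is Ricci-flat. Here $\Theta$ is a connection with values in $\mathbb R^3/\mathbb Re$, which is identified with the algebra of the two Killing fields.

Choose $b,u$ with $\det(e,b,u)=1$. Put $\nu=\det(e,b,\cdot)$ and $\Theta=(dT+\omega)u+\Theta^bb$. Then $d\omega=*_h\nu(Je)$, and
$$
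g=-\frac{(dT+\omega)^2}{Y}+\frac YZ\big[\Theta^b+\Omega\,(dT+\omega)\big]^2+Zh, \tag{1.4}
$$
where
$$
Y=\chi^{-1}(\nu,\nu)=\chi(e,b)^2-Z\chi(b,b),\qquad \Omega=\frac{\chi(e,b)\chi(e,u)-Z\chi(b,u)}{Y}.
$$

We will place $N$ nuts at the distant points $Lp_j$ of the Schwarzschild solution of (1.2), and choose $e$ only at the end. Varying $e$ is the $SL(3,\mathbb R)$ solution-generating method of [14]. The balancing of a monopole against a non-extremal black object was studied for black rings in [15]. Solving modulo an obstruction, and then removing it by a balancing condition, is a standard gluing strategy [16].

Secs. 2–4 solve (1.2), and Sec. 5 proves that the space-times are regular. Sec. 6 completes Theorems A and B, and Sec. 7 proves Theorem C. We fix a Hölder exponent $\gamma\in(0,1)$. A subscript on a Hölder space gives the power of the radius that bounds its elements, and each derivative lowers that power by one. Positive constants $c,C$ are independent of $L$.

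## 2. Perturbations of a non-degenerate horizon

Let $v_1,v_2,v_3$ be the standard basis of $\mathbb R^3$, with coordinates $X_i$. Put $\eta=\mathrm{diag}(1,-1,1)$ and $Q_0=\mathrm{diag}(1,0,-1)$. The Schwarzschild solution of (1.2) with mass $\frac12$ is
$$
h_0=dr^2+(r^2-\tfrac14)\,ds^2_{S^2},\qquad \chi_0=\mathrm{diag}(f_0^{-1},-1,f_0),\qquad f_0=\frac{2r-1}{2r+1}.
$$
It has $J_0=-Q_0\,dr/(r^2-\frac14)$. The Cartesian coordinates $x^i$ with $|x|=r$ are $h_0$-harmonic.

We parametrise nearby fields by
$$
\chi=f^{-1}\mathrm e^{-\varphi}(X_1+f\beta_1X_2+f^2\beta_3X_3)^2-\mathrm e^{2\varphi}(X_2+f\beta_2X_3)^2+f\mathrm e^{-\varphi}X_3^2, \tag{2.1}
$$
and put
$$
\alpha_1=\frac{d(f\beta_1)}f,\qquad \alpha_2=\frac{d(f\beta_2)}f,\qquad \alpha_3=\frac{d(f^2\beta_3)}{f^2}-\beta_2\alpha_1 .
$$
Then $\frac14\mathrm{tr}(J\otimes J)=\frac12(d\ln f)^2+\mathcal T$, where
$$
\mathcal T=\tfrac32d\varphi^2-\tfrac12f(\mathrm e^{-3\varphi}\alpha_1^2+\mathrm e^{3\varphi}\alpha_2^2)+\tfrac12f^2\alpha_3^2 .
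$$

Introduce the auxiliary four-metric $\hat g=f\,d\theta^2+h/f$, where $\theta$ has period $4\pi$. With all operators taken with respect to $\hat g$, the system (1.2) becomes
$$
\begin{gathered}
\mathrm{div}(\mathrm e^{-3\varphi}\alpha_1)=-f\langle\alpha_2,\alpha_3\rangle,\qquad \mathrm{div}(\mathrm e^{3\varphi}\alpha_2)=f\langle\alpha_1,\alpha_3\rangle,\\
\mathrm{div}\,\alpha_3=0,\qquad \Delta\varphi=\tfrac12f(\mathrm e^{-3\varphi}|\alpha_1|^2-\mathrm e^{3\varphi}|\alpha_2|^2),
\end{gathered} \tag{2.2}
$$
together with
$$
\mathrm{Ric}(\hat g)=S:=\mathcal T+\tfrac12\Big[\tfrac12f(\mathrm e^{-3\varphi}|\alpha_1|^2+\mathrm e^{3\varphi}|\alpha_2|^2)-f^2|\alpha_3|^2\Big](\hat g-2f\,d\theta^2). \tag{2.3}
$$
These equations come from a diffeomorphism-invariant action. Hence (2.2) alone implies $\mathcal B(\mathrm{Ric}-S)=0$, where $\mathcal B=\mathrm{div}-\frac12d\,\mathrm{tr}$.

The background $\hat g_0$ is Euclidean Schwarzschild on $\mathbb R^2\times S^2$. Polar coordinates on $\mathbb R^2$ are $\rho=\sqrt{r-1/2}$ and $\theta/2$. Our unknown is
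$$
w=(\hat g-\hat g_0,\varphi,\beta_1,\beta_2,\beta_3)\in C^{2,\gamma}_{-3/4}(\mathbb R^2\times S^2).
$$
All fields are invariant under $\theta\to\pm\theta+\text{const}$.

**Smoothness at $\rho=0$.** Let $K=f\,d\theta$, the one-form dual to $\partial_\theta$. The products $f\langle\alpha_i,\alpha_j\rangle$ are regular, because $|df|^2/f=\frac12(dK)_{\mu\nu}(dK)^{\mu\nu}$. The $\alpha_1$ and $\alpha_2$ terms of $S$ are $-\frac12\mathrm e^{\mp3\varphi}$ times the Maxwell stress tensors of $d(\beta_1K)$ and $d(\beta_2K)$. The $\alpha_3$ term is
$$
\tfrac12(f\alpha_3)^2-\tfrac12|f\alpha_3|^2\hat g+f|\alpha_3|^2K^2 .
$$
So $S$ is a smooth function of $w$ and $\partial w$.

The remaining terms that look singular are, for an invariant function $F$,
$$
\langle d\ln f,dF\rangle=\frac{2\nabla^2F(\partial_\theta,\partial_\theta)}f,\qquad \Delta\ln f=-\frac{2\,\mathrm{Ric}(\partial_\theta,\partial_\theta)}f .
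$$
On a line through the origin of $\mathbb R^2$, each is a Cartesian component of a regular tensor divided by a positive component of $\hat g$. They therefore define smooth maps from $C^{2,\gamma}$ to $C^{0,\gamma}$.

The leading operator on $\beta_i$ is $\Delta+j\langle d\ln f,d\,\cdot\rangle$, with $j=1,1,2$ for $i=1,2,3$. This is the Laplacian of the metric $h/f+4f\,ds^2_{S^{2j+1}}$ on $\mathbb R^{2j+2}\times S^2$, which is as regular as $\hat g$. So Schauder theory applies.

**Gauge.** We use a version of the DeTurck gauge (compare [17]). Let $\zeta(r/L)$ be a cut-off equal to $0$ for $r\le L/10$ and to $1$ for $r\ge L/5$. Put
$$
\xi^\lambda=\hat g^{\mu\nu}\big[\Gamma^\lambda_{\mu\nu}(\hat g)-(1-\zeta)\Gamma^\lambda_{\mu\nu}(\hat g_0)\big],
$$
using the coordinates $(\theta,x)$ wherever $\zeta\ne0$. Replace (2.3) by
$$
\mathrm{Ric}(\hat g)-S-\tfrac12(1-\zeta)\mathcal L_\xi\hat g-\tfrac12\zeta\,\mathcal L_{\xi/f}h=0. \tag{2.4}
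$$
Where $\zeta=1$, equations (2.2) and (2.4) are equivalent to
$$
d*_hJ=0,\qquad \mathrm{Ric}(h)-\tfrac14\mathrm{tr}(J\otimes J)=\tfrac12\mathcal L_\Xi h,\qquad \Xi^i=h^{jk}\Gamma^i_{jk}(h)=\xi^i/f. \tag{2.5}
$$
This system is invariant under $SL(3,\mathbb R)$, and under translations, rotations and scalings of $x$.

Write (2.2) and $-2$ times (2.4) as $E(w)=0$, with $E(w)\in C^{0,\gamma}_{-11/4}$. Solutions are smooth: one gains a derivative first on $\hat g,\varphi$, then on $\beta_1,\beta_2$, then on $\beta_3$, and repeats.

Since $\theta$ and $x^i$ are $\hat g_0$-harmonic, $E(0)=0$. For small $w$,
$$
\|DE(w)-\mathcal P\|\le C(\|w\|+L^{-1}). \tag{2.6}
$$
Here $\mathcal P$ is independent of $L$. It is the direct sum of $\Delta+2\,\mathrm{Rm}$ on symmetric tensors and the four scalar Laplacians above, all on the background. The $L^{-1}$ accounts for the terms containing $\zeta$, which have relative size $O(1/r)$.

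**The linearised operator.** Each block of $\mathcal P$ is formally self-adjoint and asymptotic to the Laplacian of $\mathbb R^3$. For weights in $(-1,0)$ it is therefore Fredholm, and its range is the annihilator of its decaying kernel [18]. The scalar blocks have no kernel, by the maximum principle. We claim that the tensor kernel is spanned by the three Hessians $\nabla^2x^i$.

A kernel element $k$ has harmonic, decaying trace and divergence, so both vanish. Thus $k$ is a static vacuum perturbation of Schwarzschild. The kernel is finite-dimensional, so we may assume that $k$ has a single multipole order $l$. We use the classical description of such perturbations [19].

- For $l=1$, and for axial $l\ge2$, a static perturbation is pure gauge.
- For $l=0$, it is pure gauge up to a change of mass. A change of mass alters the surface gravity, so it is not smooth at $\rho=0$ when the period of $\theta$ is fixed.
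- For polar $l\ge2$, it is determined up to gauge by a function $H$ satisfying
$$
\big((r^2-\tfrac14)H'\big)'=\big[l(l+1)+(r^2-\tfrac14)^{-1}\big]H .
$$
The transformation to Regge–Wheeler gauge is built from $k$ and its first derivatives, so $H$ is bounded and decays. Bounded solutions vanish at $r=\frac12$, and the maximum principle gives $H=0$.

Hence $k=\mathcal L_X\hat g_0$ for an invariant vector field $X$. The Killing transport equations with source $k$ show that $X$ extends over $\rho=0$. They also show that $X$ grows like a power of $r$ less than one, after a Killing field is subtracted. Since $k$ is transverse and trace-free, $X$ is harmonic, and so it tends to a constant vector. Subtracting a combination of the harmonic fields $\nabla x^i$ leaves a decaying harmonic field, which is zero. This proves the claim.

Let $k_i$ be $\nabla^2x^i$ times a fixed non-negative radial cut-off of compact support. We conclude that
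$$
(w,s)\mapsto\mathcal Pw-s^ik_i,\qquad \textstyle\int\langle w,k_i\rangle=0,\quad s\in\mathbb R^3, \tag{2.7}
$$
is an isomorphism onto $C^{0,\gamma}_{-11/4}$.

## 3. A nut in an external field

For $\vartheta$ near $\pi/4$, take the $\eta$-null vector
$$
v_-=\sqrt2\,(\cos\vartheta,1,\sin\vartheta).
$$
Complete it, smoothly in $\vartheta$, to a basis $(v_+,v_0,v_-)$ in which $\eta=2X_+X_-+X_0^2$. Near $\eta$ we use the coordinates
$$
q_2=\chi_{++},\quad q_1=\chi_{+0},\quad q_0=\chi_{+-}-1,\quad q_{-1}=\chi_{0-},\quad q_{-2}=\chi_{--}.
$$
The entry $\chi_{00}$ is then fixed by the determinant. The matrix $D_\tau=\mathrm{diag}(\tau^{1/2},1,\tau^{-1/2})$ acts by $q_i\to\tau^{i/2}q_i$.

On the punctured ball $0<|y|\le1$, the system (2.5) has the exact solutions
$$
h=h_c\ \text{(constant)},\qquad \chi=\eta+\frac{\varepsilon X_+^2}{|y|_{h_c}},\qquad J=v_-\otimes X_+\;d\frac{\varepsilon}{|y|_{h_c}}. \tag{3.1}
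$$
They describe a single nut. We seek nearby solutions of the form $h=h_c+k$ and $\chi=G^*\chi'$. Here $\chi'$ has the coordinates of (3.1) plus perturbations $q_i'$, with
$$
k\in C^{2,\gamma}_{1/4},\qquad q_i'\in C^{2,\gamma}_{1/4-i/2}. \tag{3.2}
$$
The weights now refer to $|y|\to0$. The constant matrix $G(c_0,c_{-1},c_{-2})\in SL(3,\mathbb R)$ is chosen smoothly, with $G(0)=1$, so that $G^*\eta$ has coordinates $(0,0,c_0,c_{-1},c_{-2})$.

On an annulus $|y|\sim\tau$, rescale $y$ by $\tau$ and act with $D_\tau$. This preserves both (2.5) and (3.1), and it makes every perturbation in (3.2) of size $O(\tau^{1/4})$. It follows that (2.5) defines a smooth map of $(\varepsilon,h_c,k,q')$ into the $C^{0,\gamma}$ spaces whose weights are lower by two. At $\varepsilon=0$ and the flat solution, its derivative in $(k,q')$ is the flat Laplacian on each component, up to constant factors.

The weights in (3.2) are non-integers greater than $-1$. For such a weight, the Dirichlet problem is uniquely solvable once the harmonic polynomials of degree below the weight are added to the space. The polynomials needed are:

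- constants in $h,q_0,q_{-1},q_{-2}$, which are supplied by $h_c$ and $G$;
- linear functions in $q_{-2}$, for which we introduce a further unknown $\sigma\in\mathbb R^3$.

The implicit function theorem now applies. Let $\varepsilon$ be small, and let $\Phi$ be boundary data close in $C^{2,\gamma}$ to the flat data $\Phi_0=(\delta,\eta)$. There are a unique small $\sigma$ and a unique nearby solution $U$ of the above form whose boundary value is $\Phi$, except that $q_{-2}$ is lowered by $\sigma\cdot y$. They depend smoothly on $(\varepsilon,\Phi,\vartheta)$ and are $O(3)$-equivariant. All the unknowns differ from their flat values by $O(\varepsilon+\|\Phi-\Phi_0\|)$.

Let $H[\Phi]$ be the harmonic extension of $\Phi$ in the coordinates $(h_{ij},q_i)$, and let $\mathbf 1_i$ be the unit vector along $q_i$. Put $H=H[\Phi]-\varepsilon\mathbf 1_2-(\sigma\cdot y)\mathbf 1_{-2}$. Up to terms quadratic in $(\varepsilon,\Phi-\Phi_0)$, we have
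$$
U=H+\frac{\varepsilon}{|y|}\mathbf 1_2\quad\text{away from }y=0,\qquad \sigma=\nabla H[\Phi]_{-2}(0). \tag{3.3}
$$
The vector $\sigma$ measures the force on the nut.

We also need a non-singular substitute for $U$:
$$
\tilde U=\zeta_0U+(1-\zeta_0)H .
$$
Here $\zeta_0$ is a radial cut-off, equal to $0$ for $|y|\le\frac14$ and to $1$ for $|y|\ge\frac12$. To first order, $\tilde U$ is a harmonic function plus $\varepsilon\zeta_0|y|^{-1}\mathbf 1_2$.

## 4. Balancing the black hole against the nuts

Put $x_j=Lp_j$. Fix $\varrho<\frac12$ so small that the balls $B_j=\{|x-x_j|\le\varrho L\}$ are disjoint. In $B_j$, set $y=(x-x_j)/(\varrho L)$ and $\varepsilon=\ell/(\varrho L)$. The parameter $\ell$ ranges over a compact subset of $(0,\infty)$.

**The fixed point.** A perturbation $w$ determines boundary data $\Phi_j(w)$ on $\partial B_j$, with
$$
\|\Phi_j-\Phi_0\|\le C(L^{-1}+L^{-3/4}\|w\|).
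$$
Let $F_j(w)$ be the result of applying $E$ to $\tilde U(\varepsilon,\Phi_j(w))$. It vanishes for $|y|\ge\frac12$, and we extend it by zero. We solve
$$
E(w)=s^ik_i+\sum_jF_j(w),\qquad \textstyle\int\langle w,k_i\rangle=0. \tag{4.1}
$$

The first-order form of $\tilde U$ gives
$$
\|F_j\|\le CL^{3/4}(\varepsilon+\|\Phi_j-\Phi_0\|^2),\qquad \|DF_j\|\le C(\varepsilon+\|\Phi_j-\Phi_0\|).
$$
By (2.6) and (2.7), equation (4.1) is then a contraction on the ball
$$
\|w\|+|s|\le C_0L^{-1/4}, \tag{4.2}
$$
provided $C_0$ and then $L$ are large. Its solution is continuous in $(\vartheta,\ell)$. By uniqueness it has the symmetry of the $p_j$. Hence $G$ is the same for every nut, and $\sigma_j=\bar\sigma p_j$ for a single number $\bar\sigma$.

By (4.2), the rescaled fields $Lw(Lx)$ are bounded in $C^{2,\gamma}_{\rm loc}$ by $C|x|^{-3/4}$. Any limit as $L\to\infty$ satisfies the flat Poisson equation on $\mathbb R^3\setminus\{0\}$, with the first-order sources found above. The singularity at the origin is removable, so Liouville's theorem determines the limit. Away from the origin and the inner half-balls, we obtain
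$$
L(\chi-\eta)(Lx)\to\frac{X_1^2-X_3^2}{|x|}+\sum_j\frac{\ell X_+^2}{|x-p_j|},\qquad L(h-\delta)(Lx)\to0. \tag{4.3}
$$
The convergence is locally in $C^2$, and uniform in the parameters. Evaluating on $(v_-,v_-)$ and using (3.3) gives
$$
L\bar\sigma\to-2\varrho\cos2\vartheta. \tag{4.4}
$$

**Choice of parameters.** Define
$$
Q=-\frac1{4\pi}\oint_{r=1}*_hJ=Q_0+O(L^{-1/4}),\qquad b=G^{-1}v_-,\qquad a=X_+\circ G .
$$
By (3.1) and (3.2), the corresponding charge of each singular solution $U_j$ is $\ell\,b\otimes a$. For a parameter $\mu\ne0,\pm1$, we set
$$
e=(Q-\mu)^{-1}b,\qquad\text{so that}\quad Qe=b \bmod e .
$$
As $L\to\infty$, we have $a(e)\to\mathcal F$ and $\eta(e,e)\to\partial_\mu\mathcal F$, where $\mathcal F=\eta(v_-,(Q_0-\mu)^{-1}v_-)$. At $\vartheta=\pi/4$,
$$
\mathcal F=\frac2{\mu(1-\mu^2)},\qquad \partial_\mu\mathcal F=\frac{2(3\mu^2-1)}{\mu^2(1-\mu^2)^2}.
$$

We impose
$$
L\bar\sigma=0,\qquad n\ell\,a(e)=1 \tag{4.5}
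$$
in one of two ways.

- **Case A.** Take $n=1$, and impose also $\eta(e,e)=3\sqrt3\,V_\infty/L$. The limiting equations have the solution $(\vartheta,\mu,\ell)=(\pi/4,\,1/\sqrt3,\,1/(3\sqrt3))$, at which $\mathcal F=3\sqrt3$.
- **Case B.** Take $n=-P$ and fix $\mu=2$. The limiting equations have the solution $(\vartheta,\ell)=(\pi/4,\,3/P)$, at which $\mathcal F=-\frac13$ and $\partial_\mu\mathcal F=\frac{11}{18}$.

Both solutions are non-degenerate. Indeed, (4.4) has a simple zero in $\vartheta$, the function $\partial_\mu\mathcal F$ has a simple zero at $\mu=1/\sqrt3$, and the remaining equation is linear in $\ell$. The equations for finite $L$ are continuous and converge uniformly. Brouwer degree therefore gives a solution for every large $L$, converging to the limiting one. We fix these parameters.

Since now $\sigma_j=0$, the solution of (4.1) and $\tilde U_j$ have the same boundary values on $B_j$ and the same image under $E$. Both are $O(L^{-1})$-close to flat in the $y$ coordinates, where this Dirichlet problem is locally injective. Hence they agree.

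We may therefore replace $\tilde U_j$ by $U_j$ in each ball. The resulting fields satisfy the gauge-fixed equations away from the $x_j$, except for the source $s^ik_i$. By (3.3), the limit (4.3) now holds away from the centres.

**Removal of $\xi$ and $s$.** Let $r_*=\min(r,|x-x_1|,\dots,|x-x_N|)$. Put $\tilde\xi=\xi$ outside the balls, and $\tilde\xi=(1-\zeta_0+\zeta_0f)\Xi$ inside them. Let $\|\tilde\xi\|$ be its $C^{2,\gamma}$ norm with weight $r_*^{-3/4}$. This is finite by (3.2) and elliptic regularity. Moreover $\tilde\xi=O(r^{-7/4})$ at infinity.

Applying $\mathcal B$ to (2.4), with its source, gives a linear elliptic equation for $\xi$. In the balls, the Bianchi identity for (2.5) gives $\Delta_h\Xi+\mathrm{Ric}(h)\Xi=0$. Both operators differ from the vector Laplacian $\Delta_0$ of $\hat g_0$ by terms of relative size $O(L^{-1/4}r^{-3/4})$. Thus
$$
|\Delta_0\tilde\xi-s^i\mathcal B_0k_i|\le CL^{-1/4}(\|\tilde\xi\|+|s|)\,r^{-3/4}r_*^{-11/4}, \tag{4.6}
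$$
with the corresponding Hölder bound.

Pair this with the bounded harmonic field $\nabla x^j$. The boundary terms vanish, both at infinity and at the nuts. The matrix
$$
\int\langle\mathcal B_0k_i,\nabla x^j\rangle=-\int\langle k_i,\nabla^2x^j\rangle
$$
is invertible, and the weight in (4.6) has bounded integral. Hence $|s|\le CL^{-1/4}(\|\tilde\xi\|+|s|)$.

Next, Kato's inequality bounds $|\tilde\xi|$ by the scalar Green potential of $|\Delta_0\tilde\xi|$. The potential of $r_*^{-11/4}$ is at most $Cr_*^{-3/4}$. With Schauder estimates, this gives $\|\tilde\xi\|\le C|s|+CL^{-1/4}\|\tilde\xi\|$.

For large $L$, these two inequalities force $s=0$ and $\tilde\xi=0$. We have solved (1.2).

**Behaviour at infinity.** For $|x|\ge2$, the rescaled fields in (4.3) have flat Laplacian $O(|x|^{-7/2})$, uniformly in $L$. So they equal a constant times $|x|^{-1}$, plus $O(|x|^{-3/2})$. Substituting back, the source is an even function of degree $-4$, plus $O(|x|^{-9/2})$. The even term has no dipole part and so produces no logarithm. Conservation of $J$ identifies the coefficient of $1/r$, and we obtain
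$$
\chi=\eta+\frac{\eta Q_\infty}{r}+O(L/r^2),\qquad h=\delta+O(1/r),\qquad Q_\infty=Q+N\ell\,b\otimes a, \tag{4.7}
$$
with corresponding bounds on derivatives.

## 5. Regularity of the space-times

We form the metric (1.3) with the vectors $e$ and $b$ just chosen.

**Identifications.** By (4.5), the flux of $*_hJe \bmod e$ is $-4\pi b$ through the horizon and $-4\pi b/n$ around each nut. We identify the orbits of $b$ with period $4\pi/|n|$. Then $\Theta$ is a connection on an $\mathbb R\times U(1)$ bundle, with Chern number $n$ at the horizon and $1$ at each nut. Since $\nu(b)=0$, the form $d\omega$ has no flux. So $T$ is a global real coordinate, and there are no Dirac–Misner strings.

**Positivity of $Y$ and $Z$.** Setting $f=1$ inside the balls for the purpose of estimates, we claim that
$$
fY\ge c,\qquad fZ\ge c/r_*. \tag{5.1}
$$
The background values are
$$
\chi_0(e,e)=\eta(e,e)+\frac{e_1^2}{r-\frac12}-\frac{e_3^2}{r+\frac12},\qquad
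\chi_0^{-1}(\nu,\nu)=\eta^{-1}(\nu,\nu)+\frac{\nu_3^2}{r-\frac12}-\frac{\nu_1^2}{r+\frac12}.
$$
As $L\to\infty$,
$$
e\to\Big(\frac1{1-\mu},-\frac{\sqrt2}\mu,-\frac1{1+\mu}\Big),\qquad \nu\to-\frac{\mathcal F}{\sqrt2}\big(1-\mu,\sqrt2\mu,-1-\mu\big).
$$
Thus $e_1^2-e_3^2\ge c$, $\nu_3^2-\nu_1^2\ge c$ and $\eta^{-1}(\nu,\nu)\to\mathcal F^2$. Also $\eta(e,e)\ge0$ in both cases. So the background satisfies (5.1).

Outside the balls, $f\chi$ and $f\chi^{-1}$ differ from their background values by $O(L^{-1/4}r^{-3/4})$. This proves the bound on $Y$ there, and the bound on $Z$ in Case B. In Case A it proves the bound on $Z$ for $r\le c_1L$, with $c_1$ small. For larger $r$, (4.3) gives
$$
LZ(Lx)\to3\sqrt3\,V(x), \tag{5.2}
$$
locally uniformly away from the centres, and (4.7) covers the region near infinity.

Inside the balls, (3.2) gives
$$
Z=\eta(e,e)+\frac{\varepsilon\,a(e)^2}{|y|_{h_c}}+O(L^{-1}|y|^{-3/4}),\qquad Y=a(e)^2+O(L^{-1}).
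$$
This covers the remaining regions and proves (5.1).

**The horizon.** Restrict the fields to a line through the origin of $\mathbb R^2$, with coordinate $\rho\in\mathbb R$. Then $h/f$ is a smooth metric invariant under $\rho\to-\rho$, and $\sqrt f$ extends as a smooth odd function.

From (2.1), the entries of $J$ are combinations of $d\ln f$, $d\varphi$ and the $\alpha_i$, with smooth even coefficients. On one-forms, $*_h=\sqrt f\,*_{h/f}$, and in particular $*_hd\ln f=2*_{h/f}d\sqrt f$. So $*_hJ$ is a smooth reflection-invariant two-form, and it has local primitives of the same kind.

Since $\nu_3\ne0$, we may use the basis $(v_3,b)$ for $\Theta$, with time coordinate $t'=T/\nu_3$. Equation (2.1) gives
$$
Z=\frac{e_1^2\,\mathrm e^{-\varphi}}f+O(1),\qquad \lambda(v_3,v_3)=-f\mathrm e^{-\varphi}+O(f^2),\qquad \lambda(v_3,b)=O(f).
$$
Here $O(f^k)$ means $f^k$ times a smooth even function. Also $\lambda(b,b)=Y/Z$ is smooth and positive. Hence
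$$
g=\mathrm e^{-\varphi}\big(e_1^2\,h/f-f\,dt'^2\big)+\dots .
$$
The omitted terms are quadratic in $\rho\,d\rho$, $\rho^2dt'$ and the angular and fibre forms, with coefficients smooth in $\rho^2$.

The bracket is $e_1^2\hat g$ continued to $\theta=it'/e_1$. Since $\hat g$ is smooth on $\mathbb R^2\times S^2$, the metric $g$ is smooth and non-degenerate in the Kruskal coordinates $\rho\,\mathrm e^{\pm t'/(2e_1)}$. So $\rho=0$ is a bifurcate Killing horizon of $v_3$, with surface gravity $1/(2|e_1|)$. Its cross-section is the circle bundle over $S^2$ with Chern number $n$. This is $S^3$ in Case A and $L(P,1)$ in Case B.

**The nuts.** Make $h_c$ Euclidean by a linear change of $y$, and act with $G$. Use the basis $(v_0,v_-)$ for $\Theta$, which is possible because $a(e)\ne0$. For fixed $L$, the weights (3.2) give
$$
\begin{aligned}
Z&=\frac{\varepsilon\,a(e)^2}{|y|}\big(1+O(|y|^{1/4})\big),& \lambda(v_-,v_-)&=\frac{|y|}{\varepsilon}\big(1+O(|y|^{1/4})\big),\\
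\lambda(v_0,v_0)&=-1+O(|y|^{1/4}),& \lambda(v_0,v_-)&=O(|y|^{3/4}).
\end{aligned}
$$
The $v_0$ component of $d\Theta$ is $O(|y|^{-5/4})$. The $v_-$ component is $n^{-1}*d|y|^{-1}+O(|y|^{-7/4})$. Radial integration from $y=0$ gives primitives for the error terms, with one more power of $|y|$.

The leading metric is therefore
$$
-dt^2+\varrho L\ell\,a(e)^2\Big[\frac{dy\cdot dy}{|y|}+|y|\,(d\psi+A_0)^2\Big],\qquad dA_0=*d|y|^{-1},
$$
where $\psi$ has period $4\pi$. This is Minkowski space, with spatial radius $R\propto|y|^{1/2}$. In its Cartesian coordinates the corrections are $O(R^{1/2})$, with first derivatives $O(R^{-1/2})$.

So $g$ extends across $R=0$ in $W^{1,p}$ for $4<p<8$. It is a weak vacuum solution there, as one sees by cutting off test functions near $R=0$. The Killing field $\partial_t$ is timelike, so the wave operator on stationary functions is elliptic, and we may pass to stationary harmonic coordinates. In them the vacuum equations form an elliptic system with right-hand side quadratic in $\partial g$. Since $p>4$, the usual bootstrap shows that $g$ is smooth [20].

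**Causality.** From (1.4),
$$
g^{-1}(dT,dT)=-Y+|\omega|_h^2/Z .
$$
Since $\nu(Qe)=0$, we have $\nu(Q_0e)=O(L^{-1/4})$. With (4.2), this gives $|d\omega|\le CL^{-1/4}r^{-7/4}$ outside the balls for $r\ge1$. Inside them, $\nu$ annihilates the leading term of $Je$, so $|d\omega|\le CL^{-2}|y|^{-5/4}$. In both regions,
$$
|d\omega|\le CL^{-1/4}r_*^{-3/2}.
$$

Near $\rho=0$, the form $d\omega$ has a smooth reflection-invariant primitive of size $O(L^{-1/4})$. Cut this primitive off at $r=2$, subtract its differential from $d\omega$, and extend the remainder by zero to $\mathbb R^3$. The remainder is closed as a distribution, because its singularities are weaker than $r_*^{-2}$. Its Biot–Savart integral completes the definition of $\omega$, and gives
$$
|\omega|_h^2\le\frac{CL^{-1/2}}{f\,r_*}.
$$
By (5.1), $|\omega|_h^2<YZ$ for large $L$. So $dT$ is timelike.

The same integral gives $\omega=O(|y|^{-1/4})$ at a nut. There $T$ is consequently $C^1$, with timelike differential $dt$. Thus $T$ is a time function on the whole exterior. By (4.7), we also have $\omega=O(r^{-3/2})$ at infinity. The black holes are regular.

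## 6. Black holes on the multi-Taub-NUT and Gibbons–Hawking instantons

**Topology and asymptotics.** In Case A, all $N+1$ Chern numbers equal one. A slice of constant $T$ is therefore the manifold (1.1) with the four-ball over $r\le\frac12$ removed.

Choose $u$ to be $\eta$-orthogonal to $e$ and $b$. If $\eta(e,e)>0$, then (4.7) shows that $Y$ and $Z$ tend to positive constants, and that $\Omega=O(1/r)$. So (1.4) approaches a circle bundle over $M^{1,3}$ with finite fibre and Chern number $N+n$, up to $O(1/r)$. In Case B this number is $N-P$, **which proves Theorem B**. In Case A with $V_\infty>0$, it is the asymptotic structure of $(N+1)$-centred Taub-NUT.

In Case A with $V_\infty=0$, we have $\eta(e,e)=0$ and $Q_\infty e=(N+1)b \bmod e$. Hence
$$
Z=\frac{(N+1)\,\eta(e,b)}r+O(r^{-2}),\qquad Y=\eta(e,b)^2+O(r^{-1}),\qquad \Omega=O(r^{-2}).
$$
The spatial part of (1.4) then approaches $\eta(e,b)$ times the Gibbons–Hawking metric with $V=(N+1)/r$, with relative error $O(1/r)$. The space-time is asymptotic to $M^{1,4}/\mathbb Z_{N+1}$.

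**The background limit.** In Case A, replace $x$ by $Lx$ and put $T=(3\sqrt3)^{3/2}L^{1/2}t$. On compact sets away from the centres, (4.3) and (5.2) give
$$
Y\to27,\qquad LZ\to3\sqrt3\,V,\qquad d\Theta^b\to*dV,\qquad \Omega=O(L^{-1}).
$$
The components of $\omega$ in the new coordinates are $O(L^{1/4})$. Substituting in (1.4), we find, after a gauge transformation of $\Theta^b$,
$$
\frac{g_L}{3\sqrt3\,L}\to-dt^2+V^{-1}(d\psi+A)^2+V\,dx\cdot dx .
$$
Elliptic estimates make the convergence smooth. In this normalisation the horizon has size $O(L^{-1/2})$, and it shrinks to the nut at $x=0$.

**The isometry group.** Let $N\ge3$, and suppose that $g_L$ has three independent Killing fields for a sequence $L\to\infty$. Killing fields are determined by their one-jets through linear transport equations. So the limit metric has three independent Killing fields on a small ball.

The instanton has no local parallel vector field. Each of these Killing fields is therefore a constant multiple of $\partial_t$ plus a local Killing field $X$ of (1.1). Since (1.1) is analytic, complete and simply connected, $X$ extends globally [21].

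The flow of $X$ rotates the three parallel Kähler forms and preserves their periods. The periods over the spheres lying above the segments $[0,p_j]$ are proportional to the vectors $p_j$. These span at least a plane, so $X$ preserves all three forms.

Each of these spheres is holomorphic for one of the complex structures and has self-intersection $-2$. It is thus the only holomorphic curve in its class, and the flow preserves it. Two of the spheres meet only at the central nut, so $X$ vanishes there. Its derivative at that point lies in $\mathfrak{su}(2)$ and preserves a complex line. The same is true of $\partial_\psi$, and such elements form a one-dimensional algebra. Hence $X$ is a multiple of $\partial_\psi$, which is a contradiction. **This proves Theorem A.**

**Comparison with the Eguchi–Hanson solution.** In Case A, write $v_3$ in the basis $(e,b,u)$. Its $b$ component tends to $e_3/\mathcal F$. The ratio of the horizon angular velocity along the $2\pi$-periodic field $2\partial_\psi$ to the surface gravity therefore tends, in absolute value, to
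$$
\frac{|e_1e_3|}{\mathcal F}=\frac\mu2=\frac1{2\sqrt3},
$$
for every $N$ and $V_\infty$.

For $N=1$ and $V_\infty=0$, this can be compared with the explicit solution in Sec. 6 of [1]. In the notation used there, the horizon shrinks as $c\to0$, and
$$
\varkappa\sqrt c\,\kappa\to\frac3{4\sqrt2},\qquad \varkappa\sqrt c\,\Omega_\psi,\ \varkappa\sqrt c\,\Omega_\phi\to\frac{\sqrt3}{8\sqrt2}.
$$
The ratio is again $1/(2\sqrt3)$.

## 7. Static black holes on hyper-Kähler ALE instantons

Let $M$ be one of Kronheimer's simply connected ALE instantons [22]. It is asymptotic to $\mathbb R^4/\Lambda$, where $\Lambda\subset SU(2)$ is finite and non-trivial. Let $\Sigma\subset M$ be the connected complement of a bounded open set with smooth boundary.

Suppose that $-W^2dt^2+\bar g$ is a static vacuum metric on $\mathbb R\times\Sigma$, with $W>0$ in the interior, and with $W=0$ and $dW\ne0$ on $\partial\Sigma$. Suppose also that $\bar g-\delta$ and $W-1$ lie in $C^{2,\gamma}_{-\tau}$ for some $\tau>1$, in the ALE chart of $M$ with radius $R$.

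We show that $\partial\Sigma$ is connected and has fundamental group $\Lambda$. This implies Theorem C. The argument adapts the doubling method of [23], using the spinorial positive mass argument for ALE spaces [24].

The field equations are $W\,\mathrm{Ric}=\nabla^2W$ and $\Delta W=0$, so $0\le W<1$. Double $\Sigma$ across its totally geodesic boundary, extend $W$ as an odd function, and put
$$
\tilde g=\tfrac14(1+W)^2\,\bar g .
$$
This metric is scalar-flat. On the original end, $1-W$ is a positive harmonic function and decays like $R^{-2}$. The second end therefore closes up to an orbifold point, where $\tilde g$ is Lipschitz in inverted coordinates.

Writing $\circ$ for the trace-free part, the conformal change formula gives
$$
\mathrm{Ric}(\tilde g)=\frac{1-W}{W(1+W)}\nabla^2W+\frac{4\,(dW\otimes dW)^\circ}{(1+W)^2}. \tag{7.1}
$$
On the original end this is $O(R^{-2\tau-2})=o(R^{-4})$. The ADM mass of a scalar-flat end is a multiple of the limiting flux of $\mathrm{Ric}(R\partial_R,\cdot)$ through large spheres [25]. So $\tilde g$ has zero mass.

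The double inherits a spin structure from $M$, and a parallel spinor of $M$ supplies an asymptotically constant spinor. Witten's argument gives a harmonic spinor with this asymptotic value, for which the integral of the squared covariant derivative is proportional to the mass. The orbifold point contributes nothing: it has zero capacity, and an $L^2$ harmonic spinor extends across it in the local cover. The spinor is thus parallel, and $\tilde g$ is Ricci-flat.

Now put $F=(1+W)/(1-W)$. A second use of the conformal change formula, together with (7.1), gives
$$
(\tilde\nabla^2F)^\circ=\frac{2W(1+W)}{(1-W)^3}\,\mathrm{Ric}(\tilde g)=0 .
$$
So $\tilde\nabla^2F$ is a multiple of $\tilde g$. Taking a divergence shows that the multiple is constant.

If the constant is non-zero, a critical point of $F$ would be a strict extremum of the harmonic function $W$, which is impossible. If it is zero, $dF$ is parallel and non-zero. In either case the proper function $W:\Sigma\to[0,1)$ has no critical points, and $\Sigma\cong\partial\Sigma\times[0,1)$. Comparing with the end $S^3/\Lambda\times[R_0,\infty)$ shows that $\partial\Sigma$ is connected and has fundamental group $\Lambda$. **This proves Theorem C.**

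The remaining possibility does occur, as the quotient of the five-dimensional Schwarzschild black hole by $\Lambda$. In that space-time the horizon encloses all the topology of the instanton.

## 8. Discussion

We have shown that regular non-degenerate vacuum black holes exist on Gibbons–Hawking instantons of every topological type, with both Taub-NUT and ALE asymptotics. The case $N=1$, $V_\infty>0$ supplies the example missing from [1]. Theorem C answers the question raised there about the Eguchi–Hanson instanton: its black hole cannot be static.

For $N\ge3$, the solutions have the smallest symmetry allowed by the rigidity theorem. They establish the analogue of Reall's conjecture for Taub-NUT and ALE asymptotics. The asymptotically flat conjecture, and the existence of an asymptotically flat vacuum black lens, are not settled by our results.

The construction has two limitations. The metrics are not given in closed form, and they are obtained only when the black hole is small compared with its distance from the nuts. Also, the centres must form a symmetric set. We expect some restriction of this kind to be necessary, since the black hole exerts a force on each nut and so lifts the moduli of the instanton. Finding all equilibrium configurations would require the forces in (4.4) to higher order.

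It would be interesting to continue these families to large horizons, and to find the cases $N=1,2$ explicitly by inverse scattering. One may also ask whether the non-Hermitian instantons of Li and Sun [26] carry black holes. Theorem C does not apply to them, so static solutions may exist there.
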